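\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}

\newcommand{\dc}{\#^\mathrm{dc}}
\newcommand{\e}{\varepsilon}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\Cf}{\mathfrak{C}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\res}{{\upharpoonright}}

\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Cb}{Cb}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\Aut}{Aut}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0
  \hbox to 0pt{\hss$#1\mid$\hss}%
  \lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}}
\def\Nind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0
  \hbox to 0pt{\hss$#1\not$\kern1.4\wd0\hss}%
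  \hbox to 0pt{\hss$#1\mid$\hss}%
  \lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\nind{\mathop{\mathpalette\Nind{}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{quest}[thm]{Question}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}

\begin{document}

\title{The Baldwin--Lachlan Characterization in Continuous Logic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that a countable continuous first-order theory is inseparably categorical if and only if it is $\omega$-stable and has no imaginary Vaughtian pairs. No minimal sets are assumed to exist. Furthermore, the only imaginaries that need to be considered are quotients of the home sort by definable pseudo-metrics.
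\end{abstract}

\maketitle

\section*{Introduction}

\noindent Baldwin and Lachlan \cite{BL} proved that a countable discrete theory is uncountably categorical exactly when it is $\omega$-stable and has no Vaughtian pairs. In continuous logic \cite{MTFMS}, the size of a model is its density character, and a theory is \emph{inseparably categorical} if it has just one model of each uncountable density character. Morley's theorem was proved in this setting by Ben Yaacov \cite{BY05} and by Shelah and Usvyatsov \cite{SU}. The Baldwin--Lachlan characterization has not transferred so well. Noquez \cite{Noquez} showed that inseparably categorical theories have no Vaughtian pairs, but Hanson \cite{CatCon} found an $\omega$-stable theory with no Vaughtian pairs that is not inseparably categorical.

The classical proof finds a strongly minimal set and shows that it controls every model. A partial generalization along these lines is given in \cite{CatCon} for theories that have suitable minimal sets, possibly in imaginary sorts. No argument of this kind can cover the general case, because the theory of infinite-dimensional Hilbert spaces is inseparably categorical and interprets no strongly minimal set.

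There is also the more basic difficulty of finding definable sets at all. The definable subsets of a type space are determined by its topometric structure, that is, by its logic topology together with the metric
\[
  d(p,q) \coloneqq \inf\{d(a,b) : a \models p,\ b \models q\}.
\]
In \cite{Topo}, Hanson asked how far tameness assumptions constrain this structure, and showed that every topometric space which occurs as a type space already occurs for a stable theory. By contrast, $\omega$-stability imposes the following constraint.

\begin{defn}[\cite{BY08}]
  A compact topometric space is \emph{CB-analyzable} if each of its non-empty closed subsets has non-empty relatively open subsets of arbitrarily small diameter.
\end{defn}

This constraint turns out to be enough to recover the Baldwin--Lachlan characterization, provided that we look for definable quotients instead of definable subsets.

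\begin{defn}
  Let $M \prec N$ be models with $M \neq N$.
  \begin{itemize}
  \item $(M,N)$ is an \emph{imaginary Vaughtian pair} if there is an $M$-definable set $D$ in some imaginary sort such that $D(M)$ is not compact and $D(M) = D(N)$.
  \item $(M,N)$ is a \emph{quotient Vaughtian pair} if there is an $M$-definable pseudo-metric $\rho$ on the home sort such that $(M,\rho)$ is not totally bounded and $M$ is $\rho$-dense in $N$.
  \end{itemize}
\end{defn}

Every quotient Vaughtian pair is an imaginary Vaughtian pair: take $D$ to be the metric closure of the set of canonical parameters of the predicates $\rho(a,y)$, so that $D(M)$ is the completion of $M/\rho$.

In this paper we will show that a countable theory is inseparably categorical if and only if it is $\omega$-stable and has no imaginary Vaughtian pairs, and that it is enough to exclude quotient Vaughtian pairs (Theorem~\ref{thm:main}). The forward direction is essentially known \cite{Noquez,CatCon}. To our knowledge, the converse was known only in the presence of minimal sets.

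The main task is to turn two orthogonal types into a quotient Vaughtian pair. Given a type $P$, we would like to identify two elements whenever they have the same type over some model and this type is orthogonal to $P$. The danger is that passing to the transitive closure and the topological closure of this relation may identify too much. We control the transitive closure with an alternating projection theorem for forking (Section~\ref{sec:alt}). We then find types $P$ for which the relation is already closed (Sections~\ref{sec:spread} and~\ref{sec:limits}). They come from types that become topometrically isolated once we take into account the distance between two independent realizations. Such types exist over every model of an $\omega$-stable theory, and they take the place of strongly minimal types.

\begin{nota}
  Throughout, $T$ is a complete theory in a countable one-sorted language whose models are not compact. Models are elementary submodels of a monster model $\Cf$, and $M^\eq$ is the expansion of $M$ by imaginary sorts, as in \cite{BU}. We do not distinguish formulas from definable predicates. We write $\dc$ for metric density character and $\cl$ for topological closure. Limits of types are topological unless they are called metric.
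\end{nota}

Several ideas used here have older sources. Section~\ref{sec:alt} is modeled on the theorem of von Neumann and Halperin on products of orthogonal projections \cite{Halperin}. Maximizing forking to obtain domination, and taking canonical bases over invariant sets, are classical techniques (see \cite{Pillay}). The comparison between metric convergence of types and convergence of their Morley sequences is the subject of \cite{BBH}. Finally, Lemma~\ref{lem:large-type} is a variant of a step in the usual proofs of Morley's theorem (cf.\ \cite{BY05}), and a form of unidimensionality, phrased in terms of homogeneous models, is used in \cite{SU}.

\section{Forking and Ranks}

\noindent Until Section~\ref{sec:main} we assume that $T$ is $\omega$-stable, i.e., that $S_1(B)$ is metrically separable for every countable set $B$. We begin with the standard facts that we need. Recall that the metric on a type space is complete and lower semi-continuous, and that the infimum defining it is attained.

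\begin{fact}[\cite{BY05,BY08}]\label{fact:omega}
  Let $M$ be a model.
  \begin{enumerate}
  \item $S_1(M)$ is CB-analyzable and $\dc S_1(M) \leq \dc M$.
  \item For every regular $\kappa > \dc M$, there is a model $N \succ M$ with $\dc N = \kappa$ that is saturated (i.e., $\kappa$-saturated, and hence strongly $\kappa$-homogeneous).
  \end{enumerate}
\end{fact}

\begin{fact}[{\cite[\S\S7--8]{BU}, \cite[\S14]{MTFMS}}]\label{fact:forking}
  Non-forking independence in $\Cf^\eq$ is invariant, symmetric, and transitive, and satisfies extension and finite character. It also has the following properties.
  \begin{enumerate}
  \item (Local character.) For every countable tuple $a$ and every set $B$, there is a countable $B_0 \subseteq B$ with $a \ind_{B_0} B$.
  \item Types over algebraically closed subsets of $\Cf^\eq$, and in particular over models, are stationary.
  \item A type $u$ over a model $N$ has a canonical base $\Cb(u) \subseteq N^\eq$, which is fixed pointwise by every automorphism of $N$ fixing $u$. For algebraically closed $A \subseteq N^\eq$, the type $u$ does not fork over $A$ if and only if $\Cb(u) \subseteq A$.
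  \item A type over a model $M$ is definable, and its definition gives its non-forking extensions. Moreover, $a \ind_M B$ if and only if every condition $\varphi(x) < \e$ over $MB$ that is satisfied by $a$ is satisfied in $M^\eq$.
  \end{enumerate}
\end{fact}

Local character has two familiar consequences. There is no increasing chain of types of length $\omega_1$ in finitely many variables that forks at every successor step. Also, a separable set is independent from all but countably many members of any independent family.

We write $p \res B$ for the restriction of $p$ to $B$. If $p$ is a type over a model, then $p|B$ is the restriction to $B$ of the non-forking extension of $p$ to $\Cf$. For $M \preceq N$, the map $p \mapsto p|N$ from $S_1(M)$ to $S_1(N)$ is continuous (by definability) and isometric (by extension). Note that a type over a model $M$ is algebraic if and only if it is realized in $M^\eq$.

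\begin{defn}
  Let $p$ and $q$ be types over models, possibly of imaginary or infinite tuples. They are \emph{weakly orthogonal over} a set $B$ containing both domains if $a \ind_B b$ for all $a \models p|B$ and $b \models q|B$. They are \emph{orthogonal}, written $p \perp q$, if this holds for every such $B$. The theory $T$ is \emph{unidimensional} if for every model $M$, no two non-algebraic types in $S_1(M)$ are orthogonal.

  We say that $a$ \emph{dominates} $b$ over $M$ if $B \ind_M a$ implies $B \ind_M b$ for every set $B$.
\end{defn}

A failure of weak orthogonality over $B$ persists over every larger set, so orthogonality depends only on the non-forking extensions to $\Cf$. By local character, if two types over $M$ are not orthogonal, then this is witnessed over some $M' \succeq M$ with $\dc M' = \dc M$.

\begin{lem}\label{lem:orth}
  Let $M \preceq N$ and let $P$ be a type over $M$.
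  \begin{enumerate}
  \item The types in $S_1(M)$ that are weakly orthogonal to $P$ over $M$ form a metrically closed set, as do those that are orthogonal to $P$.
  \item If $\tp(N/M) \perp P$ and $\tp(b/N) \perp P$, then $\tp(b/M) \perp P$.
  \item If $\tp(a/M) \perp P$ and $a$ dominates $N$ over $M$, then $\tp(N/M) \perp P$.
  \end{enumerate}
\end{lem}
\begin{proof}
  (1) If $r_n \to r$ metrically and $a \models r$, then there are $a_n \models r_n$ converging to $a$. If $a_n \ind_M e$ for every $n$, then $a \ind_M e$ by definability of $\tp(e/M)$. For orthogonality, apply this over each larger model.

  (2) Let $B \supseteq M$ with $b \ind_M B$, and let $e \models P|B$. We may assume that $Be \ind_{Mb} N$, so that $B \ind_M Nb$. The first hypothesis gives $e \ind_B N$. Thus $e \models P|BN$, and since $b \ind_N B$, the second hypothesis gives $e \ind_{BN} b$. Therefore $e \ind_B b$.

  (3) Let $B \supseteq M$ with $N \ind_M B$, and let $e \models P|B$. We will only use the case $a \in N$, in which $a \ind_M B$ and hence $a \ind_M Be$. Domination gives $N \ind_M Be$, so $N \ind_B e$. In general, it is enough to treat the case in which $B$ is a $|N|^+$-saturated model. Choose $B_0 \subseteq B$ of size at most $|N|$ containing $M$, and move $a$ over $N$ so that $a \ind_N B_0e$. Then $a \ind_M B_0$, and the same computation gives $N \ind_M B_0e$. Finite character finishes the proof.
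\end{proof}

Given types $r_i \in S_1(M_i)$ for $i \in I$ and an ultrafilter $\Uc$ on $I$, we write $\prod_\Uc r_i$ for the type of $(a_i)_\Uc$ over $\prod_\Uc M_i$, where $a_i \models r_i$. Ultraproducts are regarded as submodels of $\Cf$, over any model common to all the factors.

\begin{lem}\label{lem:ultra}
  Let $M^* \preceq N^*$ be an ultraproduct of pairs $M_i \preceq N_i$, and let $a = (a_i)_\Uc$ and $b = (b_i)_\Uc$ be tuples in $(N^*)^\eq$.
  \begin{enumerate}
  \item If $a_i \ind_{M_i} b_i$ for every $i$, then $a \ind_{M^*} b$.
  \item If $p$ is a type over a model contained in every $M_i$ and $a_i \models p|M_ib_i$ for every $i$, then $a \models p|M^*b$.
  \item If $(M^*,N^*)$ is an ultrapower of $(M,N)$, then $N \ind_M M^*$.
  \end{enumerate}
\end{lem}
\begin{proof}
  For (1), suppose that $\varphi(a,b,m) < \delta < \e$ with $m = (m_i)_\Uc \in M^*$. For $\Uc$-most $i$ we have $\varphi(a_i,b_i,m_i) < \delta$, so there is $m'_i \in M_i^\eq$ with $\varphi(m'_i,b_i,m_i) < \delta$. Then $\varphi((m'_i)_\Uc,b,m) < \e$, and Fact~\ref{fact:forking}(4) applies. Part (2) follows from \L o\'s's theorem applied to the definition of $p$, and (3) is a special case of (2).
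\end{proof}

Fix $\e > 0$. Let $X_0 = S_1(\Cf)$, obtain $X_{\alpha+1}$ from $X_\alpha$ by removing all relatively open sets of diameter at most $\e$, and take intersections at limit stages. These sets are closed and invariant under automorphisms, and by CB-analyzability they are eventually empty. For a $1$-type $r$ over a model, let $\rk_\e(r)$ be the largest $\alpha$ with $r|\Cf \in X_\alpha$. By compactness, $\rk_\e$ attains a maximum on each non-empty closed subset of $S_1(N)$, and it does so on a closed set.

\begin{defn}
  For $M \preceq N$, the \emph{projection onto $M$} is the continuous map $\pi_M : S_1(N) \to S_1(N)$ given by $\pi_M r = (r \res M)|N$.
\end{defn}

The fixed points of $\pi_M$ are the types that do not fork over $M$.

\begin{lem}\label{lem:rank}
  For any $r \in S_1(N)$ we have $\rk_\e(\pi_M r) \geq \rk_\e(r)$, and the inequality is strict if $d(r,\pi_M r) > \e$.
\end{lem}
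\begin{proof}
  Let $s = r|\Cf$ and $s' = (\pi_M r)|\Cf$. Given a finite tuple $b$, choose $g \in \Aut(\Cf/M)$ with $gN \ind_M b$. Since $gs$ does not fork over $gN$, transitivity shows that $gs \res Mb$ does not fork over $M$, so it equals $s' \res Mb$. Thus $s'$ is a limit of conjugates of $s$ over $M$.

  Let $\alpha = \rk_\e(r)$. These conjugates lie in $X_\alpha$, so $s' \in X_\alpha$. As $s'$ is invariant over $M$, each of them has distance $d(r,\pi_M r)$ from $s'$. If this is greater than $\e$, then $s' \in X_{\alpha+1}$.
\end{proof}

\section{Alternating Projections}\label{sec:alt}

\noindent Fix models $M_0 \preceq N$. For $r,s \in S_1(N)$, let
\[
  \langle r,s \rangle \coloneqq \tp(bc/M_0), \quad\text{where } b \models r,\ c \models s, \text{ and } b \ind\nolimits_N c.
\]
If $M_0 \preceq M \preceq N$, then $\pi_M$ is self-adjoint with respect to this pairing:
\begin{equation}\label{eq:adjoint}
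  \langle \pi_M r, s \rangle = \langle r, \pi_M s \rangle.
\end{equation}
Indeed, by transitivity each side is the type over $M_0$ of a realization of $r \res M$ and a realization of $s \res M$ that are independent over $M$.

\begin{prop}[Alternating Projections]\label{prop:alt}
  Let $\Mc$ be a non-empty family of models between $M_0$ and $N$, and let $A = \bigcap_{M \in \Mc} M^\eq$. Fix $a \in N$, and let $\Oc$ be the smallest subset of $S_1(N)$ that contains $\tp(a/N)$ and is closed under $\pi_M$ for every $M \in \Mc$. If $c \equiv_A a$ and $c \ind_A N$, then
  \[
    \tp(ac/M_0) \in \cl\{\langle r,r \rangle : r \in \Oc\}.
  \]
\end{prop}
\begin{proof}
  Let $Z$ be the closure in the statement, let $r_0 = \tp(a/N)$, and let
  \[
    K = \{u \in \cl\Oc : \langle r_0,u \rangle \in Z\}.
  \]
  The map $u \mapsto \langle r_0,u\rangle$ amounts to restriction to $M_0a$, so it is continuous and $K$ is closed.

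  \emph{Claim.} For any $M_1,\dots,M_n \in \Mc$, some $u \in K$ is fixed by each $\pi_{M_i}$.

  \emph{Proof of claim.} Let $h = \pi_{M_1}\cdots\pi_{M_n}\pi_{M_n}\cdots\pi_{M_1}$. By \eqref{eq:adjoint}, $h$ is self-adjoint, so
  \[
    \langle r_0, h^{2k}r_0 \rangle = \langle h^k r_0, h^k r_0 \rangle \in Z
  \]
  for every $k$. Hence $C_0 \coloneqq \cl\{h^{2k}r_0 : k < \omega\}$ is contained in $K$. By continuity, $h^2$ maps $C_0$ into itself. For $m \geq 1$, let $C_m$ be the set of points of $C_{m-1}$ at which $\rk_{1/m}$ is largest. These sets are closed and non-empty, so they have a common point $u$.

  By Lemma~\ref{lem:rank}, no projection lowers any rank. It follows by induction that $h^2u \in C_m$ for every $m$. Thus every $\rk_{1/m}$ stays constant while the $4n$ projections making up $h^2$ are applied to $u$ in turn. By the strict part of Lemma~\ref{lem:rank}, none of them moves $u$. \hfill $\square_{\text{claim}}$

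  By compactness, some $u \in K$ is fixed by $\pi_M$ for every $M \in \Mc$. Then $\Cb(u) \subseteq A$. The set $A$ is algebraically closed, so $u$ does not fork over $A$. No projection $\pi_M$ with $M \in \Mc$ changes the restriction of a type to $A$, so $u$ extends $\tp(a/A)$. By stationarity, $u = \tp(c/N)$, and therefore $\tp(ac/M_0) = \langle r_0,u \rangle \in Z$.
\end{proof}

For the rest of this section, assume that $N$ is saturated and that $\kappa = \dc N$ is regular and larger than $\dc M_0$. The next lemma provides many models to project onto.

\begin{lem}\label{lem:hull}
  For any $a \in N$ and any $M_1 \prec N$ with $\dc M_1 < \kappa$, there is a model $M$ with $M_1 \preceq M \preceq N$ such that $a \ind_{M_1} M$ and $a$ dominates $N$ over $M$.
\end{lem}
\begin{proof}
  First fix a finite tuple $b \in N$. If $a$ does not dominate $b$ over a model $M'$, then there is a finite tuple $c$ with $c \ind_{M'} a$ and $c \nind_{M'} b$, and hence $c \nind_{M'a} b$. Extend $M'c$ to a model $M''$ of the same density character with $a \ind_{M'} M''$. Then $\tp(b/M''a)$ forks over $M'a$. Starting from $M_1$ and taking completions of unions at limit stages, this process must stop after countably many steps. So there is $M' \succeq M_1$ with $\dc M' = \dc M_1$ and $a \ind_{M_1} M'$ over which $a$ dominates $b$. By saturation, we may take $M' \prec N$.

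  This domination persists over any $M'' \succeq M'$ with $a \ind_{M'} M''$. Indeed, $B \ind_{M''} a$ implies $BM'' \ind_{M'} a$, hence $BM'' \ind_{M'} b$, and hence $B \ind_{M''} b$.

  Now list the finite tuples from a dense subset of $N$ in order type $\kappa$, and treat them one after another. We obtain a continuous chain of submodels of $N$, each of density character less than $\kappa$ and independent from $a$ over $M_1$. Let $M$ be its union. Then $a \ind_{M_1} M$, and $a$ dominates each listed tuple over $M$. By finite character and density, $a$ dominates $N$ over $M$.
\end{proof}

\begin{defn}
  For a type $P$ over $M_0$, possibly in an imaginary sort, let $\Mc_P$ be the family of models $M$ with $M_0 \preceq M \preceq N$ and $\tp(N/M) \perp P$. The \emph{$P$-core} of $N$ is
  \[
    A_P \coloneqq \bigcap_{M \in \Mc_P} M^\eq.
  \]
\end{defn}

Note that $N \in \Mc_P$. The set $A_P$ contains $M_0$, is algebraically closed, and is invariant under $\Aut(N/M_0)$.

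\begin{prop}\label{prop:core}
  Let $P$ be a type over $M_0$ and let $a \in N$.
  \begin{enumerate}
  \item Suppose that $M_0 \preceq M_1 \prec N$, $\dc M_1 < \kappa$, and $\tp(a/M_1) \perp P$. Then there is $M \in \Mc_P$ with $M \succeq M_1$ and $a \ind_{M_1} M$. In particular, $a \ind_{M_1} A_P$.
  \item If $c \equiv_{A_P} a$ and $c \ind_{A_P} N$, then
    \[
      \tp(ac/M_0) \in \cl\{\langle r,r \rangle : r \in S_1(N),\ r \perp P\}.
    \]
  \end{enumerate}
\end{prop}
\begin{proof}
  The model given by Lemma~\ref{lem:hull} belongs to $\Mc_P$ by Lemma~\ref{lem:orth}(3), which proves (1). For (2), apply Proposition~\ref{prop:alt} to $\Mc_P$. The algebraic type $\tp(a/N)$ is orthogonal to $P$, and by Lemma~\ref{lem:orth}(2), each $\pi_M$ with $M \in \Mc_P$ preserves orthogonality to $P$. So every type in $\Oc$ is orthogonal to $P$.
\end{proof}

\section{The Spread of a Type}\label{sec:spread}

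\noindent Proposition~\ref{prop:core} only produces topological limits, and these need not preserve orthogonality. In this section we find types at which such limits are forced to be metric.

\begin{defn}
  The \emph{spread} of $r \in S_1(M)$ is $\sigma(r) \coloneqq d(a,a')$, where $a$ and $a'$ are realizations of $r$ that are independent over $M$.

  A type $p \in S_1(M)$ is \emph{$\sigma$-atomic} if for every $\e > 0$ there are a neighborhood $U$ of $p$ and a $\delta > 0$ such that every $r \in U$ with $|\sigma(r) - \sigma(p)| < \delta$ satisfies $d(r,p) \leq \e$.
\end{defn}

In a discrete theory, the non-algebraic $\sigma$-atomic types are the generic types of minimal formulas. In Hilbert space, the type of $v + w$, with $v \in M$ and $w$ orthogonal to $M$, has spread $\sqrt{2}\|w\|$. There every type is $\sigma$-atomic, since weak convergence and convergence of norms together imply strong convergence.

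\begin{lem}\label{lem:spread}
  Spread is preserved by non-forking extensions and vanishes exactly on algebraic types. Moreover, $|\sigma(r) - \sigma(s)| \leq 2d(r,s)$ and $\sigma(\prod_\Uc r_i) = \lim_\Uc \sigma(r_i)$.
\end{lem}
\begin{proof}
  The first sentence is immediate. For the inequality, take $a \models r$ and $b \models s$ with $d(a,b) = d(r,s)$, and compare $ab$ with an independent copy $a'b'$. The last statement follows from Lemma~\ref{lem:ultra}(1).
\end{proof}

\begin{lem}\label{lem:exists}
  For every model $M$, there is a non-algebraic $\sigma$-atomic type in $S_1(M)$.
\end{lem}
\begin{proof}
  For an open set $W \subseteq S_1(M) \times \Rb$, write $Y(W) = \{r : (r,\sigma(r)) \in W\}$. Let $W_0 = S_1(M) \times (0,\infty)$. Since $M$ is not compact, $Y(W_0)$ is non-empty.

  Suppose that $Y(W_n)$ is non-empty. By CB-analyzability, applied to $\cl Y(W_n)$, there is an open set $U$ such that $U \cap Y(W_n)$ is non-empty and has diameter at most $2^{-n}$. Pick $r_n \in U \cap Y(W_n)$, and let $W_{n+1}$ be an open neighborhood of $(r_n,\sigma(r_n))$ whose closure is contained in $W_n \cap (U \times \Rb)$. Then $\diam Y(W_{n+1}) \leq 2^{-n}$.

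  The sequence $(r_n)_{n<\omega}$ is Cauchy. Let $p$ be its metric limit. By Lemma~\ref{lem:spread}, $\sigma(r_n) \to \sigma(p)$, so $(p,\sigma(p)) \in \cl W_{n+1} \subseteq W_n$ for every $n$. Therefore $\sigma(p) > 0$, and the sets $W_n$ witness that $p$ is $\sigma$-atomic.
\end{proof}

\begin{lem}\label{lem:uniform}
  Let $M_0$ be $\aleph_1$-saturated and let $p \in S_1(M_0)$ be $\sigma$-atomic. For every $\e > 0$, there are a neighborhood $U$ of $p$ and a $\delta > 0$ such that for every $M \succeq M_0$ and every $r \in S_1(M)$, if $r \res M_0 \in U$ and $|\sigma(r) - \sigma(p)| < \delta$, then $d(r,p|M) \leq \e$.
\end{lem}
\begin{proof}
  Take $U$ and $\delta$ as in the definition, with $U$ given by a single condition $\varphi(x) < 1$. Choose a separable $C_0 \prec M_0$ over which $\varphi$ is defined and over which $p$ does not fork. Given $r$, choose a separable model $C$ with $C_0 \preceq C \prec M$ over which $r$ does not fork. By saturation, there is $g \in \Aut(\Cf/C_0)$ with $gC \subseteq M_0$. The type $r' = (g(r \res C))|M_0$ lies in $U$ and has the same spread as $r$. Since non-forking extension is isometric and $g(p|C) = p|gC$, we get
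  \[
    d(r,p|M) = d(r \res C, p|C) = d(r',p) \leq \e. \qedhere
  \]
\end{proof}

\begin{cor}\label{cor:core-detects}
  Let $M_0 \prec N$ and $P$ be as in Proposition~\ref{prop:core}, with $M_0$ $\aleph_1$-saturated. Let $a \in N$ realize a $\sigma$-atomic type $p \in S_1(M_0)$. If $a \ind_{M_0} A_P$, then $p \perp P$.
\end{cor}
\begin{proof}
  Take $c$ as in Proposition~\ref{prop:core}(2). Then $c \models p|N$, so $d(a,c) = \sigma(p)$. Hence there is a net of types $r_i \in S_1(N)$, each orthogonal to $P$, with $r_i \res M_0 \to p$ and $\sigma(r_i) \to \sigma(p)$. By Lemma~\ref{lem:uniform}, $r_i \to p|N$ metrically. By Lemma~\ref{lem:orth}(1), $p \perp P$.
\end{proof}

\section{Limits of Orthogonal Types}\label{sec:limits}

\noindent We now show that orthogonality to a $\sigma$-atomic type is preserved by ultraproducts. The obstacle is that in an ultraproduct $M^* \preceq N^*$ of pairs, saturation of $N^*$ gives no control over whether a realization of a type forks with $M^*$. The following lemma lets us force independence by adding parameters that are easy to find in $N^*$.

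\begin{lem}[Complements]\label{lem:complement}
  Let $p \in S_1(M)$, let $a \models p$, and let $b$ be any tuple. There is a countable (possibly finite or empty) Morley sequence $c$ in $p$ such that $c \ind_M b$ and $bc$ dominates $a$ over $M$.
\end{lem}
\begin{proof}
  Let $c$ be a countable Morley sequence in $p$ with $c \ind_M b$, and suppose that $bc$ does not dominate $a$ over $M$. Then there is a model $M' \succeq M$ with $M' \ind_M bc$ and $M' \nind_M a$. Let $a_1,a_2,\dots$ be a Morley sequence in $\tp(a/M')$ that is independent from $abc$ over $M'$.

  The sequence $a,a_1,a_2,\dots$ is a Morley sequence over $M'$, so it is an indiscernible set. It is not independent over $M$. If it were, its extension to a Morley sequence of length $\omega_1$ would also be independent over $M$, while a single finite tuple from $M'$ would fork with every term. So for some $k$, the tuple $c' = (a_1,\dots,a_k)$ is independent over $M$ and $a \nind_M c'$.

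  By transitivity, $c' \ind_M bc$. Hence $cc'$ is again a Morley sequence in $p$ that is independent from $b$ over $M$. Furthermore $a \nind_{Mbc} c'$, since otherwise we would have $c' \ind_M abc$.

  Start with the empty sequence and repeat this step, taking unions at limit stages. The type of $a$ forks at every step, so the process stops at a countable stage.
\end{proof}

\begin{defn}
  An \emph{image} of $p \in S_1(M_0)$ is a type $P = \tp(e/M_0)$, where $e$ is a real or imaginary element of $\dcl(M_0a)$ for some $a \models p$. Having fixed $a$ and $e$, for any $a' \models p$ we write $f(a')$ for the unique $e'$ with $a'e' \equiv_{M_0} ae$.
\end{defn}

\begin{prop}\label{prop:closed}
  Let $P$ be an image of a $\sigma$-atomic type $p \in S_1(M_0)$. For each $i \in I$, let $M_i \succeq M_0$ and let $r_i \in S_1(M_i)$ be weakly orthogonal to $P$ over $M_i$. Assume that either
  \begin{itemize}
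  \item $M_0$ is $\aleph_1$-saturated or
  \item $M_i = M_0$ for every $i \in I$.
  \end{itemize}
  Then $\prod_\Uc r_i \perp P$ for every ultrafilter $\Uc$ on $I$.
\end{prop}
\begin{proof}
  Let $M^* = \prod_\Uc M_i$. Every elementary extension of $M^*$ embeds over $M^*$ in an ultrapower of $M^*$. By Lemma~\ref{lem:ultra}(3), the non-forking extension of $\prod_\Uc r_i$ to this ultrapower is again an ultraproduct of the types $r_i$, with repetitions. It is therefore enough to prove, for all families as in the statement, that $\prod_\Uc r_i$ is weakly orthogonal to $P$ over $M^*$.

  Choose $|M_i|^+$-saturated models $N_i \succ M_i$ and realizations $b_i \in N_i$ of $r_i$. Let $N^* = \prod_\Uc N_i$ and $b = (b_i)_\Uc$. Fix $e \models P|M^*$. We need to show that $e \ind_{M^*} b$.

  Choose $a \models p$ with $f(a) = e$ and $a \ind_{M_0e} M^*$, so that $a \models p|M^*$. By Lemma~\ref{lem:complement}, there is a countable Morley sequence $c$ in $p|M^*$ such that $c \ind_{M^*} b$ and $bc$ dominates $a$ over $M^*$. In each $N_i$, choose a Morley sequence $c_i$ in $p|M_i$ of the same length with $c_i \ind_{M_i} b_i$. By Lemma~\ref{lem:ultra}(2), $(c_i)_\Uc \equiv_{M^*b} c$. After applying an automorphism over $M^*b$ to $a$, $e$, and $c$, we may assume that $c$ lies in $N^*$.

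  Take an ultrapower $(M^{**},N^{**})$ of $(M^*,N^*)$ such that $N^{**}$ contains some $a'$ with $a' \equiv_{M^*bc} a$. By Lemma~\ref{lem:ultra}(3), $bc \ind_{M^*} M^{**}$. Since $bc$ dominates $a'$ over $M^*$, we get $a' \ind_{M^*} M^{**}$, and so $a' \models p|M^{**}$.

  The pair $(M^{**},N^{**})$ is an ultraproduct of the original pairs, with repetitions. Index its factors by $j$, and let $(a_j)$ represent $a'$. Along the ultrafilter we have $\tp(a_j/M_0) \to p$ and, by Lemma~\ref{lem:spread}, $\sigma(\tp(a_j/M_j)) \to \sigma(p)$. Therefore
  \[
    d(\tp(a_j/M_j), p|M_j) \to 0,
  \]
  by Lemma~\ref{lem:uniform} in the first case and by the definition of $\sigma$-atomicity in the second. Using the saturation of $N_j$, we may change the representatives of $a'$ so that $a_j \models p|M_j$ for every $j$.

  Now $f(a_j) \models P|M_j$, so $f(a_j) \ind_{M_j} b_j$ by hypothesis. The type of $a_jf(a_j)$ over $M_0$ does not depend on $j$, so $(f(a_j))$ represents $f(a')$. By Lemma~\ref{lem:ultra}(1), $f(a') \ind_{M^{**}} b$. Together with $b \ind_{M^*} M^{**}$, this gives $f(a') \ind_{M^*} b$. Since $f(a') \equiv_{M^*b} e$, we are done.
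\end{proof}

\begin{cor}\label{cor:weak}
  Let $M$ be any model and let $p \in S_1(M)$ be $\sigma$-atomic. If $r \in S_1(M)$ is weakly orthogonal to $p$ over $M$, then $r \perp p$.
\end{cor}
\begin{proof}
  Apply the second case of Proposition~\ref{prop:closed} with $P = p$ and with $I$ a singleton.
\end{proof}

\section{Construction of a Vaughtian Pair}

\noindent In this section we assume that $T$ is not unidimensional. Fix an $\aleph_1$-saturated model $M_0$ and orthogonal non-algebraic types $q_1,q_2 \in S_1(M_0)$. Fix a saturated model $N \succ M_0$ of regular density character $\kappa > \dc M_0$, in which all cores will be computed. Finally, use Lemma~\ref{lem:exists} to fix a non-algebraic $\sigma$-atomic type $p \in S_1(M_0)$.

It may happen that no non-algebraic type is orthogonal to $p$. Our first use of cores corrects this by passing to an image.

\begin{lem}\label{lem:image}
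  Some non-algebraic image $P$ of $p$ is orthogonal to $q_1$ or to $q_2$.
\end{lem}
\begin{proof}
  Let $A = A_{q_2}$ and let $a \in N$ realize $p$. If $a \ind_{M_0} A$, then $p \perp q_2$ by Corollary~\ref{cor:core-detects}, and we take $P = p$.

  Otherwise, let $u \in S_1(N)$ be the non-forking extension of $\tp(a/A)$. It forks over $M_0$, so there is $e \in \Cb(u) \subseteq A$ with $e \notin M_0^\eq$. Every automorphism of $N$ over $M_0a$ preserves $A$, hence fixes $u$, and hence fixes $e$. Since $N$ is saturated, $e \in \dcl(M_0a)$. Thus $P = \tp(e/M_0)$ is a non-algebraic image of $p$. By invariance of $A$, every realization of $P$ in $N^\eq$ lies in $A$.

  Suppose that $P$ is not orthogonal to $q_1$. By saturation, there are a model $M_1$ with $M_0 \preceq M_1 \prec N$ and $\dc M_1 < \kappa$, a realization $b \in N$ of $q_1|M_1$, and a realization $e' \in N^\eq$ of $P$ such that $b \nind_{M_1} e'$. But $\tp(b/M_1) \perp q_2$, so $b \ind_{M_1} A$ by Proposition~\ref{prop:core}(1). Since $e' \in A$, this is a contradiction.
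\end{proof}

Fix such a $P$, and let $q \in \{q_1,q_2\}$ be orthogonal to it.

\begin{defn}
  For $a,b \in \Cf$, write $R(a,b)$ if there is a model $M \succeq M_0$ such that $a \equiv_M b$ and $\tp(a/M) \perp P$. Write $E(a,b)$ if there is $c$ such that $R(a,c)$ and $R(b,c)$.
\end{defn}

Both relations are symmetric and invariant over $M_0$. Taking $M \ni a$ shows that $R$ is reflexive, so $R$ implies $E$.

\begin{lem}\label{lem:E}
  $E$ is an equivalence relation that is type-definable over $M_0$. Two realizations of $p$ that are independent over $M_0$ are not $E$-equivalent.
\end{lem}
\begin{proof}
  If $M_i$ witnesses $R(a_i,b_i)$ for each $i \in I$, then $\prod_\Uc M_i$ witnesses $R((a_i)_\Uc,(b_i)_\Uc)$, by \L o\'s's theorem and Proposition~\ref{prop:closed}. So $R$ defines a closed subset of $S_2(M_0)$. By compactness, so does $E$.

  \emph{Claim.} For $a,b \in N$, we have $E(a,b)$ if and only if $a \equiv_{A_P} b$.

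  \emph{Proof of claim.} Suppose first that $R(a,b)$. By local character, this has a witness $M_1$ with $\dc M_1 = \dc M_0$, and by saturation we may take $M_1 \prec N$. Proposition~\ref{prop:core}(1) gives $a \ind_{M_1} A_P$ and $b \ind_{M_1} A_P$, so $a \equiv_{A_P} b$ by stationarity. If $E(a,b)$, then a witness $c$ can be found in $N$, and so $a \equiv_{A_P} c \equiv_{A_P} b$.

  Conversely, suppose that $a \equiv_{A_P} b$. Choose $c \equiv_{A_P} a$ with $c \ind_{A_P} N$. If $r \in S_1(N)$ is orthogonal to $P$, then realizations of $\langle r,r \rangle$ satisfy $R$. Since $R$ is closed, Proposition~\ref{prop:core}(2) gives both $R(a,c)$ and $R(b,c)$. \hfill $\square_{\text{claim}}$

  As $N$ realizes every $3$-type over $M_0$, the claim shows that $E$ is an equivalence relation.

  Suppose that independent realizations of $p$ are $E$-equivalent. Any two realizations of $p$ are each independent from some third one, so all realizations of $p$ in $N$ have the same type over $A_P$. For every finite $B \subseteq A_P$, one of them realizes $p|M_0B$. Hence they are all independent from $A_P$ over $M_0$, and Corollary~\ref{cor:core-detects} gives $p \perp P$. This is absurd, since $a \nind_{M_0} f(a)$ for $a \models p$.
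\end{proof}

It is well known that type-definable equivalence relations give rise to imaginaries in continuous logic. We include the short argument in the form that we need.

\begin{lem}\label{lem:rho}
  There is an $M_0$-definable pseudo-metric $\rho$ that vanishes on $E$-equivalent pairs and takes the value $1$ on pairs of independent realizations of $p$.
\end{lem}
\begin{proof}
  For $s,s' \in S_2(M_0)$, write $s \approx s'$ if there are $b$, $b'$, and $c$ such that $E(b,b')$, $bc \models s$, and $b'c \models s'$. This relation is closed, being a continuous image of a closed subset of $S_3(M_0)$. It is an equivalence relation by Lemma~\ref{lem:E} and the homogeneity of $\Cf$. Therefore $S_2(M_0)/{\approx}$ is a compact Hausdorff space.

  Let $a$ and $a'$ be independent realizations of $p$. Since they are not $E$-equivalent, $\tp(aa'/M_0) \not\approx \tp(a'a'/M_0)$. By Urysohn's lemma, there is a $[0,1]$-valued formula $\psi(x,z)$ over $M_0$ that is constant on $\approx$-classes and has $\psi(a,a') = 1$ and $\psi(a',a') = 0$. Let
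  \[
    \rho(x,y) = \sup_z |\psi(x,z) - \psi(y,z)|. \qedhere
  \]
\end{proof}

\begin{prop}\label{prop:VP}
  If $T$ is $\omega$-stable and not unidimensional, then $T$ has a quotient Vaughtian pair.
\end{prop}
\begin{proof}
  Let $b \in N$ realize $q$. By Proposition~\ref{prop:core}(1), there is $M \in \Mc_P$ with $b \ind_{M_0} M$. Since $q$ is not algebraic, $b \notin M$, so $M \neq N$.

  Let $\rho$ be as in Lemma~\ref{lem:rho}. The terms of a Morley sequence in $p$ have pairwise $\rho$-distance $1$. By elementarity, $M$ contains arbitrarily large finite sets with pairwise $\rho$-distances greater than $\frac{1}{2}$, so $(M,\rho)$ is not totally bounded.

  Finally, fix $a \in N$, and choose $a' \equiv_M a$ with $a' \ind_M a$. Since $M \in \Mc_P$, we have $\tp(a/M) \perp P$. Hence $R(a,a')$, and so $\rho(a,a') = 0$. By Fact~\ref{fact:forking}(4), for every $\e > 0$ there is $m \in M$ with $\rho(a,m) < \e$. Therefore $M$ is $\rho$-dense in $N$.
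\end{proof}

\section{Saturation of Inseparable Models}

\noindent It remains to pass from unidimensionality to categoricity. The parameters witnessing that two types are not orthogonal need not lie in a given model, and we use Corollary~\ref{cor:weak} to get around this.

\begin{lem}\label{lem:large-type}
  Let $\mu$ be an infinite cardinal and let $N$ be a model with $\dc N > \mu$. There is a non-algebraic $q \in S_1(N)$ such that for every $M \prec N$ with $\dc M \leq \mu$, the type $q \res M$ is a metric limit of types realized in $N$.
\end{lem}
\begin{proof}
  For some $\e > 0$, there is an $\e$-separated set $X \subseteq N$ of size $\mu^+$. Regard $X$ as a subset of $S_1(N)$, and let $F$ be the closed set of its complete accumulation points (i.e., the types all of whose neighborhoods contain $\mu^+$ elements of $X$). By compactness, every subset of $X$ of size $\mu^+$ has a point of $F$ in its closure. No type in $F$ is algebraic, since a condition $d(x,b) < \frac{1}{2}\e$ holds for at most one element of $X$.

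  By CB-analyzability, there is a sequence of non-empty relatively open subsets of $F$ with diameters tending to $0$, each containing the closure of the next. Let $q$ be a common point of these sets.

  Fix $M$ as in the statement and $\eta > 0$. Choose an open set $U \ni q$ with $\diam(F \cap \cl U) \leq \eta$. Since $\dc S_1(M) \leq \mu$, there is $Y \subseteq X \cap U$ of size $\mu^+$ whose elements have types over $M$ that are pairwise within $\eta$. Pick $y \in Y$ and $q' \in F \cap \cl Y$. Then $d(q,q') \leq \eta$, and by lower semi-continuity, $d(q' \res M, \tp(y/M)) \leq \eta$. So $d(q \res M, \tp(y/M)) \leq 2\eta$.
\end{proof}

\begin{lem}\label{lem:realize}
  ($T$ unidimensional.) Let $M \prec N$, with $N$ $\aleph_1$-saturated. If $N$ contains an uncountable Morley sequence in a non-algebraic type $q \in S_1(M)$, then $N$ realizes every $p \in S_1(M)$.
\end{lem}
\begin{proof}
  Since there is no forking chain of length $\omega_1$, we can find $t \in S_1(N)$ extending $p$ and a separable $C \prec N$ such that $t \res MC$ has no forking extension to $N$. This remains true when $C$ is enlarged. We will show that $t$ is algebraic.

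  Suppose not. Then $t$ is not orthogonal to $q$. Enlarge $C$ so that neither $t$ nor $q|N$ forks over $C$. Using $\aleph_1$-saturation, enlarge it again so that $t \res C$ and $q|C$ are not weakly orthogonal over $C$. Since $C$ is separable, some term $y$ of the Morley sequence has $y \ind_M C$. Then $y \models q|MC$, and so $y \ind_C M$.

  Choose $a \models t \res C$ with $a \nind_C y$ and $a \ind_{Cy} M$. By transitivity, $ay \ind_C M$. Hence $a \models t \res MC$, by stationarity, and $a \nind_{MC} y$. So $\tp(a/N)$ is a forking extension of $t \res MC$, which is a contradiction.
\end{proof}

\begin{prop}\label{prop:saturated}
  If $T$ is $\omega$-stable and unidimensional, then every inseparable model of $T$ is saturated.
\end{prop}
\begin{proof}
  Let $N$ be inseparable, let $B \subseteq N$ with $\mu \coloneqq |B| + \aleph_0 < \dc N$, and let $r_0 \in S_1(B)$. Take $q \in S_1(N)$ as in Lemma~\ref{lem:large-type}. By local character, there are a model $M \prec N$ containing $B$ with $\dc M \leq \mu$ and an extension $r \in S_1(M)$ of $r_0$ such that
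  \begin{itemize}
  \item $q$ does not fork over $M$ and
  \item $r$ has no forking extension to $N$.
  \end{itemize}
  Let $q_0 = q \res M$, which is not algebraic. Let $p \in S_1(M)$ be a non-algebraic $\sigma$-atomic type.

  \emph{Claim.} For every $n < \omega$ and $\eta > 0$, there are $y_1,\dots,y_n \in N$ and a Morley sequence $z_1,\dots,z_n$ in $q_0$ with $d(y_k,z_k) < \eta$ for each $k$.

  \emph{Proof of claim.} Suppose that we have such tuples $\bar{y}$ and $\bar{z}$ of length $n$. Choose $M' \prec N$ containing $M\bar{y}$ with $\dc M' \leq \mu$. By the choice of $q$, there are $y_{n+1} \in N$ and $z_{n+1} \models q \res M' = q_0|M'$ with $d(y_{n+1},z_{n+1}) < \eta$. Replace $\bar{z}$ by a conjugate over $M'$ that is independent from $z_{n+1}$ over $M'$. This preserves its type over $M\bar{y}$, and now $z_{n+1} \ind_M \bar{z}$. \hfill $\square_{\text{claim}}$

  \emph{Claim.} $p$ is a metric limit of types realized in $N$.

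  \emph{Proof of claim.} For each non-empty finite $s \subseteq \omega_1$, use the first claim with $\eta = 1/|s|$ to choose $(y_{\alpha,s})_{\alpha \in s}$ and $(z_{\alpha,s})_{\alpha \in s}$. Let $\Uc$ be an ultrafilter containing $\{s : \alpha \in s\}$ for every $\alpha < \omega_1$, and let $(M^*,N^*)$ be the corresponding ultrapower of $(M,N)$. As $\Uc$ is countably incomplete, $N^*$ is $\aleph_1$-saturated. The elements $(y_{\alpha,s})_\Uc = (z_{\alpha,s})_\Uc$ lie in $N^*$, and by Lemma~\ref{lem:ultra}(2) they form a Morley sequence in $q_0|M^*$ of length $\omega_1$.

  By Lemma~\ref{lem:realize}, some $(a_s)_\Uc \in N^*$ realizes $p|M^*$. Along $\Uc$ we have $\tp(a_s/M) \to p$ and, by Lemma~\ref{lem:spread}, $\sigma(\tp(a_s/M)) \to \sigma(p)$. Since $p$ is $\sigma$-atomic, the convergence is metric. \hfill $\square_{\text{claim}}$

  Every realization of $r$ is independent from $N$ over $M$, so $r$ is weakly orthogonal over $M$ to every type in $S_1(M)$ that is realized in $N$. By the second claim and Lemma~\ref{lem:orth}(1), $r$ is weakly orthogonal to $p$ over $M$. By Corollary~\ref{cor:weak}, $r \perp p$. Since $T$ is unidimensional, $r$ must be algebraic. Therefore $r_0$ is realized in $N$.
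\end{proof}

\section{Main Theorem}\label{sec:main}

\noindent We no longer assume that $T$ is $\omega$-stable.

\begin{thm}\label{thm:main}
  For any complete continuous first-order theory $T$ in a countable language with non-compact models, the following are equivalent.
  \begin{enumerate}
  \item $T$ is inseparably categorical.
  \item $T$ is $\omega$-stable and has no imaginary Vaughtian pairs.
  \item $T$ is $\omega$-stable and has no quotient Vaughtian pairs.
  \item $T$ is $\omega$-stable and unidimensional.
  \end{enumerate}
\end{thm}
\begin{proof}
  (2) implies (3) because quotient Vaughtian pairs are imaginary Vaughtian pairs. (3) implies (4) by Proposition~\ref{prop:VP}. (4) implies (1) by Proposition~\ref{prop:saturated} and the uniqueness of saturated models.

  For completeness, we give the usual argument that (1) implies (2). By \cite[Thm.\ 5.2]{BY05}, an inseparably categorical theory is $\omega$-stable. So by Fact~\ref{fact:omega}, its models of density character $\aleph_1$ and $\aleph_2$ are saturated. Suppose that $(M,N)$ is an imaginary Vaughtian pair, witnessed by a set $D$ definable over a countable $B \subseteq M$. Add to the language the sort of $D$, constants for $B$, and predicates for the distance to the smaller model. Every pair elementarily equivalent to $(M,N)$ in this language is a Vaughtian pair for $D$, so we may assume that $\dc M = \dc N = \aleph_1$.

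  Every model of density character $\aleph_1$ containing $B$ is isomorphic to $M$ over $B$, and so has a proper elementary extension of density character $\aleph_1$ in which $D$ does not grow. Since $D$ is definable, it also does not grow when we complete the union of a chain along which it is constant. Iterating $\omega_2$ times gives a model $M'$ with $\dc M' = \aleph_2$ and $D(M') = D(M)$. But $M'$ is saturated and $D(M)$ is not compact, so $\dc D(M') = \aleph_2$. This is a contradiction.
\end{proof}

In particular, the counterexample of \cite{CatCon} represents the only way in which the classical statement can fail: every $\omega$-stable theory that is not inseparably categorical has a Vaughtian pair in some definable quotient of its home sort.

Baldwin and Lachlan also proved that an uncountably categorical theory has either $1$ or $\aleph_0$ countable models. Our proof does not attach a dimension to separable models, and it leaves the continuous version of that statement unresolved.

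\begin{quest}
  Does every inseparably categorical theory have either $1$ or $\aleph_0$ separable models?
\end{quest}

Finally, the problem raised in \cite{Topo} of describing the type spaces of tame theories can be posed for inseparably categorical theories. Their discrete counterparts have finite Morley rank, which suggests a constraint beyond CB-analyzability.

\begin{quest}
  If $T$ is inseparably categorical, is $\rk_\e(p)$ finite for every $p \in S_1(\Cf)$ and every $\e > 0$?
\end{quest}

\end{document}
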